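\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sg}{\operatorname{sign}}
\newcommand{\sect}[1]{\bigskip\noindent{\bf #1}\par\nobreak\medskip}
\newcommand{\stat}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\medskip\noindent{\it Proof.}\ }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}
\centerline{\Large\bf Scherk Saddle Towers of Any Genus}
\smallskip
\centerline{\Large\bf with Prescribed Ends}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In 2009 da Silva and Ramos Batista found a two-parameter family of embedded saddle towers with genus two and eight nearly parallel Scherk-ends. We show that, for every $g\ge0$ and $k\ge3$, almost any $2k$ horizontal unit vectors with zero sum are the end directions of an embedded minimal surface of genus $g$ in $\R^3/\Z e_3$. For six ends, every balanced choice of distinct directions occurs. When $g+k$ is even, we also desingularize almost any $k$ planes through a common line with genus $g$. The proof is a signed count of surfaces in a solid torus, which turns out to be the logarithmic derivative of the meander determinant.
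\end{abstract}

\sect{1. Introduction}

By a {\it saddle tower} we mean a connected, properly embedded minimal surface in $\R^3/\Z e_3$ with finite genus $g$ and $2k$ ends, all of Scherk type. The unit vectors along its ends add up to zero. In genus zero and for distinct directions this is the only restriction. The surfaces were constructed by Karcher \cite{Ka} and classified by P\'erez and Traizet \cite{PT}. For $k=2$, Meeks and Wolf \cite{MW} proved that only Scherk's surfaces occur, whatever the genus.

Less is known when $g>0$ and $k\ge3$. Symmetric examples were given in \cite{Ka}, \cite{MRB} and \cite{HMR}. Da Silva and Ramos Batista \cite{SRB} raised the problem of desingularizing several planes that meet along one line. They obtained a two-parameter family with $(g,k)=(2,4)$, close to two limit-surfaces of finite total curvature, and examples of every even genus followed in \cite{YLR}. Traizet \cite{T} and Chen \cite{Ch} glued genus-zero towers along planar graphs. Chen, Connor and Li \cite{CCL} constructed examples of arbitrary genus and number of ends by opening small necks between almost parallel planes.

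These constructions either impose symmetries or start from a degenerate configuration, so they reach only special directions. In this paper the directions are prescribed in advance. Let $\U_k$ be the manifold of all $u=(u_1,\dots,u_{2k})$, where the $u_j$ are distinct unit vectors of $\R^2$, in counterclockwise order and with zero sum. Let $\sigma$ be the $180^\circ$-rotation about $Ox_3$. The submanifold $\U_k^\sigma=\{u_{j+k}=-u_j\}$ describes $k$ planes through this axis.

We do not use Weierstra\ss\ data. Instead we count surfaces in a solid torus whose boundary consists of $2k$ vertical circles, by the degree theory of Tomi--Tromba \cite{TT} and White \cite{W1}, \cite{W3}. The ordinary degree vanishes, because the surfaces come in circles of vertical translates. We therefore count these circles, in the spirit of Fuller's index \cite{F}, and then let the torus grow. A small vertical drift added to the minimal surface equation serves twice: it allows us to compute the count, and it prevents the surface from falling apart in the limit.

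Our results are the following.

\stat{Theorem 1.1.} {\it Let $g\ge0$ and $k\ge3$.

i) For every $u$ in an open dense subset of full measure in $\U_k$, there is a saddle tower of genus $g$ whose $2k$ ends have directions $u$.

ii) If $g+k$ is even, then for every $u$ in an open dense subset of full measure in $\U_k^\sigma$ there is such a saddle tower, and it is invariant under $\sigma$.

iii) If $k=3$, there is such a saddle tower for every $u\in\U_3$.

\noindent Moreover, suppose that $g+k-1$ has no proper divisor greater than or equal to $k-1$. Then $e_3$ generates the translation group of each of these surfaces, lifted to $\R^3$. This holds whenever $k\ge g+2$, and whenever $g+k-1$ is prime.}
\medskip

For the type $(2,4)$ of \cite{SRB}, items (i) and (ii) both apply and the period is primitive. Up to rotation, they cover almost all of the five-dimensional space of balanced directions, and almost all of the three-dimensional space of four planes through a line.

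One would like to have a tower with primitive period for all $g$, all $k\ge3$ and all $u\in\U_k$. We do not prove that much. For $k\ge4$ the exceptional directions of Definition 3.1 are left open, and without the divisibility condition our surface might cover a tower of smaller genus. The method also gives no information on the reflectional symmetries and Gaussian geodesics of \cite{SRB}.

\sect{2. Preliminaries}

We write $S^1=\R/\Z$ and $d=g+k-1$, so that a saddle tower has Euler characteristic $-2d$. Items (i) and (ii) are proved together. In the {\it symmetric case}, which gives (ii), all boundary curves, functions, surfaces and normal fields are required to be $\sigma$-invariant.

\stat{Definition 2.1.} A {\it Scherk-end} of direction $v$, $|v|=1$, is an annular end asymptotic to $\{y+rv:r\ge0\}\times S^1$ for some $y\in\R^2$. Its flux is $v$.

\stat{Theorem 2.1.} (Meeks--Rosenberg \cite{MR}). {\it A properly embedded minimal surface in $\R^2\times S^1$, with compact boundary and finite total curvature, has finitely many ends. Each is conformally a punctured disc, asymptotic to a plane, a helicoid or a flat vertical annulus. In particular, if the area grows linearly, all of them are Scherk-ends.}

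\stat{Definition 2.2.} Take $2k$ points on the unit circle. A {\it matching} $\mu$ is a union of $k$ disjoint chords joining them, and $\ell(\mu)$ is its length. Let $c(\mu,\nu)$ be the number of closed curves obtained by drawing $\mu$ on one hemisphere and $\nu$ on the other. The {\it meander matrix} is $G_{\mu\nu}=s^{\,k-c(\mu,\nu)}$. For a $\sigma$-invariant set of points, $G^\sigma$ is its restriction to the $\sigma$-invariant matchings.
\medskip

Put $t=s^2$ and consider the normalized Chebyshev polynomials
\[
P_j=\prod_{1\le l\le j/2}\Bigl(1-4t\cos^2\frac{l\pi}{j+1}\Bigr),\qquad
\tau_j=\prod_{1\le l\le j/2}\Bigl(1-4t^2\cos^2\frac{(2l-1)\pi}{2j}\Bigr).
\]

\stat{Theorem 2.2.} (Di Francesco--Golinelli--Guitter \cite[(5.6)]{DGG}). {\it We have
\[
\det G=\prod_{j=2}^kE_j^{\binom{2k}{k-j}},\qquad
E_j=\frac{P_jP_{j-2}}{P_{j-1}^2}=1-\frac{t^{j-1}}{P_{j-1}^2}.
\]}

\stat{Theorem 2.3.} (Martin--Saleur, Graham--Lehrer; see \cite{GL}, \cite{CP}, \cite{MS}). {\it We have
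\[
\det G^\sigma=\prod_{\substack{2\le j\le k\\ j\equiv k\ (2)}}(E^\sigma_j)^{\binom{k}{(k-j)/2}},\qquad
E_j^\sigma=\begin{cases}\tau_{j/2}^2-t^{j-1},&j\text{ even},\\ \tau_j+2t^j,&j\text{ odd}.\end{cases}
\]}

\noindent REMARK: In those references, Theorem 2.3 concerns diagrams on an annulus with $k$ marked points. Contractible loops have weight $\delta$ and the other loops have weight $\alpha$. For odd $k$ there is one through-string, and we take its twist parameter to be $1$. The factors are $T_j(\delta)+2-\alpha^2$ for even $j$ and $T_j(\delta)+2$ for odd $j$, where $T_j(2\cos\theta)=2\cos j\theta$. Our form follows by passing to the quotient by $\sigma$, with $\delta=s^{-2}$ and $\alpha=s^{-1}$.

\stat{Lemma 2.1.} {\it Let $k\ge3$ and $d\ge k-1$. The coefficient of $t^d$ in $\log E_k$ is nonzero. If $d$ is odd, so is the coefficient of $t^d$ in $\log E_k^\sigma$.}

\pf All coefficients of $1/P_{k-1}$ are positive, which gives the first claim. The odd part of $\log E^\sigma_k$ is $-\operatorname{artanh}(t^{k-1}/\tau_{k/2}^2)$ for even $k$, and $\operatorname{artanh}(2t^k/\tau_k)$ for odd $k$. For $j\ge2$, the series $1/\tau_j$ has positive coefficients in all even degrees. \eop

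\sect{3. The exceptional directions}

\stat{Definition 3.1.} A {\it network} is a finite connected graph whose vertices are distinct points of $\R^2$ and whose edges are segments, together with $2k$ numbered rays issuing from vertices, called {\it legs}. Multiple edges and crossings are allowed. At each vertex, the outgoing unit vectors must add up to zero, and their number must be even and at least four.

We call $u\in\U_k$ {\it exceptional} if some network with at least $2$ and at most $d$ vertices has leg directions $u$. We call $u\in\U_k^\sigma$ {\it $\sigma$-exceptional} if there is such a network in which legs $j$ and $j+k$ always issue from opposite points.
\medskip

By the monotonicity formula, a vertex of a network has degree at most $2k$, with equality only if the network is a cone about that vertex. Hence only finitely many graphs occur for given $d$ and $k$.

\stat{Lemma 3.1.} {\it (a) The sum of an odd number $\ge3$ of unit vectors in an open half-plane has norm greater than $1$.

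(b) Suppose an even number $\ge4$ of unit vectors add up to zero. Mark some of them, pairwise distinct, so that the rest lie in an open half-plane. Then two marked vectors are linearly independent.}

\pf (a) Order the vectors by angle as $w_{-m},\dots,w_m$. For $l\ge1$, the angles from $w_0$ to $w_l$ and $w_{-l}$ add up to less than $\pi$. Thus $\langle w_l+w_{-l},w_0\rangle>0$.

(b) Otherwise the marked vectors are none, one, or an opposite pair. The first and last cases make the unmarked vectors add up to zero, which is impossible. The second contradicts (a). \eop

Call a vertex {\it extreme} if it is an extreme point of the convex hull of all vertices. If the legs at an extreme vertex have distinct directions, then two of them are independent, by (b).

\stat{Lemma 3.2.} {\it The exceptional set has closure of measure zero in $\U_k$, and so has the $\sigma$-exceptional set in $\U_k^\sigma$. For $k=3$, every exceptional $u$ lies in $\U_3^\sigma$, and no $u$ is $\sigma$-exceptional.}

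\pf Both sets are semialgebraic, so it suffices to show that they have empty interior. Otherwise, for one fixed graph, the vertices $y_a$ can be chosen as smooth functions of $u$ on an open set. Let leg $j$ issue from $y_{a(j)}$. Differentiate the balancing condition at $a$, take the inner product with $y_a$ and sum over $a$. Each edge contributes zero, since it is orthogonal to the derivative of its own unit direction. We get
\[
\sum_j\langle y_{a(j)},du_j\rangle=0 .
\]
On $\U_k$ the only constraints are $du_j\perp u_j$ and $\sum du_j=0$. Hence there is $c\in\R^2$ with $y_{a(j)}-c$ parallel to $u_j$ for all $j$. In the symmetric case the same holds with $c=0$. An extreme vertex has two independent legs, so it equals $c$. The network then has only one vertex, a contradiction.

Now let $k=3$. A network with two or more vertices is not a cone about one of them, because another, extreme vertex has two independent legs. So all degrees are $4$, and the vectors at each vertex form two opposite pairs. The network is therefore a union of three lines, and $u\in\U_3^\sigma$. In the symmetric case all three lines pass through the origin, which leaves room for one vertex only. \eop

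\stat{Lemma 3.3.} {\it Fix $u\in\U_k$, and consider the networks with vertices in the open unit disc whose $j$-th leg passes through the point $u_j$. Their extreme vertices form a countable set.}

\pf For a fixed graph, such a network is a minimum point of the convex function $\sum_{\rm edges}|y_a-y_b|+\sum_j|y_{a(j)}-u_j|$. On the segment between two minimum points $y$ and $y'$, every summand is affine. So $y'_a-y_a$ is parallel to each leg at $y_a$, and it vanishes if $y_a$ is extreme. Thus each vertex of each graph contributes at most one point. \eop

\sect{4. The auxiliary equation}

Let $N$ be a unit normal of a surface $M$, with vertical component $N_3$. Let $A$ be the second fundamental form, $\vec H=\Delta_Mx$ the mean curvature vector and $\eta$ the outer conormal. Given a smooth function $f$ on the ambient space, we call $M$ an {\it $f$-surface} if
\begin{equation}
\vec H=fN_3N. \label{eq}
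\end{equation}
The equation does not depend on the sign of $N$, so the strong maximum principle and unique continuation apply to any two $f$-surfaces. Vertical planes are $f$-surfaces for every $f$. Hence a compact $f$-surface lies over the convex hull of the horizontal projection of its boundary. We say that $M$ is {\it flat} if $N_3\equiv0$, in which case its components lie in vertical planes. The first variation formula reads
\begin{equation}
\int_M\operatorname{div}_MZ=\int_{\partial M}\langle Z,\eta\rangle-\int_MfN_3\langle N,Z\rangle. \label{fv}
\end{equation}

Let $D$ be the closed unit disc, with distinct points $p_1,\dots,p_{2k}$ on $\partial D$. In Sections 4--6 we allow $k\ge2$ and assume $|f|\le\frac12$. The domain $W$ will be a solid torus $D\times\R/T\Z$, the cylinder $D\times\R$, or a cylinder closed at one or both ends by a cap. The cap is a fixed smooth convex surface of revolution with $|\vec H|>\frac12$. The curve $\Gamma\subset\partial W$ consists of the verticals through the $p_j$, continued over each cap by arcs that project onto a matching.

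A {\it solution} is a properly embedded $f$-surface $M\subset W$, possibly disconnected, with $\partial M=\Gamma$. At each infinite end of $W$ we require its translates to converge smoothly to $\mu\times\R$, for some matching $\mu$.

We need three formulas. First take $Z=\varphi\,\bar x$ in (\ref{fv}), where $\bar x=(x_1,x_2,0)$ and $\varphi$ is $1$ or $e^{-|x_3-z|/2}$. Since $\operatorname{div}_M\bar x=1+N_3^2$ and $|N_3\langle N,\bar x\rangle|\le\frac12$, we obtain
\begin{equation}
\int_M\varphi\le2\int_{\partial M}\varphi. \label{area}
\end{equation}
This gives uniform local area bounds and excludes components without boundary. Next, $\Delta_Mx_3=fN_3^2$. So, away from the caps, the flux $\Phi(z)=\int_{M\cap\{x_3=z\}}|\nabla x_3|$ satisfies
\begin{equation}
\Phi(z')-\Phi(z)=\int_{M\cap\{z<x_3<z'\}}fN_3^2. \label{flux}
\end{equation}
Finally, the Gau\ss--Bonnet theorem gives
\begin{equation}
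\int_M|A|^2=\int_Mf^2N_3^2-4\pi\chi(M)+2\int_{\partial M}\kappa_g. \label{gb}
\end{equation}

Define $n(M)=-\chi(M)$ in a solid torus and $n(M)=k-\chi(M)$ in the other domains. This number is additive when $M$ is cut along regular levels consisting of $k$ arcs. It is nonnegative on each piece, because a compact piece has at most $k$ boundary curves.

Near $\Gamma$, every solution lies in a wedge of fixed angle less than $\pi$. Along the verticals this is the convex hull property. Along any compact part of $\Gamma$, push the components of $\partial W\setminus\Gamma$ slightly inwards, fixing $\Gamma$ and keeping $|\vec H|>\frac12$. By the interior and boundary maximum principles, no solution crosses the moving surface.

The next lemma adapts the compactness argument of Choi--Schoen \cite{CS} and White \cite{W2} to equation (\ref{eq}).

\stat{Lemma 4.1.} {\it Let $M_i$ be properly embedded $f_i$-surfaces, where $f_i\to f$ and the boundaries converge smoothly. Assume locally bounded area, bounded $\int|A|^2$, and a uniform wedge condition along the boundary. Then a subsequence converges to a smooth, properly embedded $f$-surface $M$. The convergence is smooth, with finite multiplicity, away from a finite set $S\subset M\setminus\partial M$. Components with boundary have multiplicity one. In any small ball about a point of $S$, some component of $M_i$ contains at least two of the converging sheets, for large $i$.}

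\pf By the usual blow-up argument, $|A|$ is bounded wherever $\int|A|^2$ is small. This gives smooth convergence away from a finite set $S$, at whose points we may assume that the curvature blows up. The limit is embedded there by the maximum principle. At a boundary point outside $S$, the wedge leaves no room for a sheet without boundary, so the multiplicity is one.

Let $x\in S$. Since $M$ has finite total curvature, $|A|\operatorname{dist}(\cdot,x)\to0$ at $x$. The link of any tangent cone at $x$ is thus an embedded union of great circles, together with one semicircle if $x$ is a boundary point. In the boundary case the wedge excludes great circles. The density is then $\frac12$, and Allard's boundary theorem \cite{Al} gives smooth convergence near $x$, a contradiction.

In the interior, each local component of $M\setminus\{x\}$ has density one, so it extends smoothly by Allard's theorem. The maximum principle allows only one such component. If the component of $M_i$ on which the curvature blows up contained a single sheet, Allard's theorem would again give smooth convergence. \eop

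For solutions in the domains $W$, inequality (\ref{area}) shows that every component of the limit has boundary. Hence $S=\emptyset$ and the convergence is smooth.

Let $L$ be the linearization of (\ref{eq}), acting on normal fields that vanish on $\Gamma$. It is the Laplacian plus lower order terms. A solution is {\it nondegenerate} if $L$ is invertible. We then put $\sg M=(-1)^m$, where $m$ is the total algebraic multiplicity of the positive eigenvalues. On a flat component $L=\Delta-f\partial_3$, which is invertible and contributes $+1$.

A variation $\delta f$ changes (\ref{eq}) by $\delta f\,N_3N$. On a non-flat component, $N_3$ vanishes on no open set. By unique continuation, no nonzero element of the cokernel of $L$ is orthogonal to all these variations. This remains true if $\delta f$ must be supported in a given open set that meets every component. It also holds in the symmetric case, because the vertical part of an invariant normal field is an invariant function.

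The Sard--Smale theorem therefore gives the usual degree theory; see \cite{W1}, and \cite{RS} for orientations when $L$ is not self-adjoint. Let $W$ be compact, and let $f$, $W$ and $\Gamma$ depend on $r\le2$ parameters. After a small perturbation of $f$, which is unnecessary where the family is already regular, the solutions with a given $n$ form an oriented $r$-manifold. Its projection to the parameters has local degree $\sg M$ at nondegenerate solutions. This projection is proper by (\ref{area}), (\ref{gb}) and Lemma 4.1.

The following count is essentially due to White \cite{W3}; see also \cite{HW}.

\stat{Lemma 4.2.} {\it Let $W$ have two caps, carrying the matchings $\mu$ and $\nu$. For generic $f$ we have $\sum_M\sg M\,s^{n(M)}=G_{\mu\nu}$.}

\pf We show that $\sum\sg M\,s^{-\chi(M)}=s^{-c}$ for any system $\Gamma$ of $c$ disjoint curves on $\partial W$, by induction on $c$. The case $c=0$ is trivial. Each coefficient is a degree, so we may deform $f$ to $0$ and $W$ to a round ball.

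Choose a disc component of $\partial W\setminus\Gamma$, and shrink it to a small round disc about a point $x$. Let $\Gamma'$ be the union of the other curves. As the radius tends to zero, any varifold limit of solutions is stationary away from $\Gamma'$. It therefore lies in the convex hull of $\Gamma'$, which misses $x$. By monotonicity, the component bounded by the small circle stays near $x$, so it is the planar disc. The solutions are thus exactly the unions of this strictly stable disc with the solutions for $\Gamma'$, and the induction step follows.

In the symmetric case we shrink the disc and its $\sigma$-image together, towards a pole if they coincide. This is possible unless $\Gamma$ is a single curve whose sides are exchanged by $\sigma$. Such a curve is equivariantly isotopic to a great circle, which bounds only the planar disc. \eop

\sect{5. The counting problem}

Let $W$ be a solid torus. A regular level set shows that each component of a solution has an even number of boundary circles. Its boundary is then null-homologous modulo $2$ in $\partial W$, so the component separates $W$ and is orientable. In particular its Euler characteristic is even. A component with two boundary circles is a flat annulus, by the convex hull property, and any other component has $n>0$.

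Let $\tilde M\subset D\times\R$ be the lift of $M$. For regular values $z\le z'$ of $x_3$ put
\[
n(M;z,z')=-n(M;z',z)=k-\chi\bigl(\tilde M\cap\{z\le x_3\le z'\}\bigr).
\]
Each regular level has Euler characteristic $k$. Hence $n(M;z,z'')=n(M;z,z')+n(M;z',z'')$.

Take a loop of embedded surfaces with boundary $\Gamma$. Divide it into arcs $\gamma_1,\dots,\gamma_r$ so that all surfaces of $\gamma_l$ have a common regular value $z_l$. Let $M_l$ be the final point of $\gamma_l$, and define the {\it winding number} of the loop as
\begin{equation}
\sum_{l=1}^rn(M_l;z_l,z_{l+1}),\qquad z_{r+1}=z_1. \label{wind}
\end{equation}
The number $n(M;z,z')$ is locally constant in $M$ while $z$ and $z'$ remain regular. So (\ref{wind}) is independent of the choices, and it defines an integral cohomology class of degree one on the space of surfaces. The loop of vertical translates of $M$ has winding number $\pm n(M)$.

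A path of functions $f_\lambda$ is {\it admissible} if it starts at a negative function and ends at a positive one. By (\ref{flux}),
\begin{equation}
\int fN_3^2=0\quad\text{on each component of a solution}. \label{zero}
\end{equation}
Thus there is no solution with $n>0$ at the endpoints. For a generic admissible path and $n>0$, the pairs $(M,\lambda)$ with $n(M)=n$ form a closed oriented $1$-manifold. Let $I_{k,n}$ be its total winding number, and let $J_{k,n}$ be the part due to connected surfaces.

Admissible paths form a convex set. By cobordism, these integers depend neither on the path, nor on $T$, nor on the points $p_j$. If $J_{k,n}\ne0$, then every admissible path has a connected solution with $n(M)=n$, because a path without such solutions would be regular and would give zero. We put
\[
I_k=\sum_{n>0}I_{k,n}s^n,\qquad J_k=\sum_{n>0}J_{k,n}s^n,
\]
and write $I_k^\sigma$ and $J_k^\sigma$ in the symmetric case.

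\sect{6. Solution of the counting problem}

Fix an integer $m$. We consider only solutions with $n\le m$, and we compute modulo $s^{m+1}$.

Note first that a limit of translates of solutions with bounded $\int|A|^2$ is again a solution. Indeed, it has finite total curvature. Its translates towards an infinite end therefore subconverge to unions of disjoint planar strips, that is, to some $\mu\times\R$. The matching $\mu$ is unique by continuity. The limit has $n\le m$, because $n$ is additive and nonnegative.

\stat{Lemma 6.1.} {\it For small $\Lambda>0$, every solution in $D\times\R$ with $f\equiv\pm\Lambda$ and $n\le m$ is flat.}

\pf By reflection we may take the plus sign. Suppose that $M_i$ are non-flat solutions with $\Lambda_i\to0$, all going from $\mu$ to $\nu$. By (\ref{flux}), $\ell(\nu)-\ell(\mu)=\Lambda_i\int N_3^2>0$. Then (\ref{gb}) bounds their total curvature. Choose $v$ between $\ell(\mu)$ and $\ell(\nu)$ which is not the length of any matching, and translate $M_i$ so that $\int_0^1\Phi=v$. A subsequence converges smoothly to a solution with $f=0$. Its flux is constant, so it equals both $v$ and the length of a matching, a contradiction. \eop

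Fix such a $\Lambda<\frac14$. We use four {\it blocks}:
\begin{itemize}
\item $\sB$ is a cylinder with a bottom cap, with $f<0$ everywhere and $f=-\Lambda$ outside a compact set;
\item $\sB^*$ is its reflection in a horizontal plane, with the sign of $f$ reversed;
\item $\sK_+$ is $D\times\R$, with $f=-\Lambda$ for $x_3\le-1$ and $f=\Lambda$ for $x_3\ge1$;
\item $\sK_-$ is like $\sK_+$, with the two signs exchanged.
\end{itemize}

On a strip of width at most $2$, the Dirichlet operator $\Delta\mp\Lambda\partial_3-\zeta$ is invertible for $\operatorname{Re}\zeta>-1$. So, on a block solution, $L$ is Fredholm of index zero between the H\"older spaces of fields that tend to zero at infinity, and it has finitely many positive eigenvalues. As in Section 4, we perturb $f$ on a compact set so that all block solutions are nondegenerate.

A {\it chain} is a compact domain obtained by joining blocks along long stretches on which $f=\pm\Lambda$. It either has two caps or is a solid torus.

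\stat{Lemma 6.2.} {\it Each block has finitely many solutions with $n\le m$. If the stretches of a chain are long enough, its solutions with $n\le m$ are nondegenerate. They correspond bijectively to the choices of one solution per block, with equal matchings across each stretch and total $n\le m$. Under this correspondence the numbers $n$ add and the signs multiply.}

\pf Take a sequence of solutions on one block, or on chains whose stretches tend to infinity. By (\ref{area}), every unit interval contains a level where $\Phi$ is at most a fixed constant. Then (\ref{flux}) bounds $|f|\int N_3^2$ on any stretch where $f$ is constant, and (\ref{gb}) bounds the total curvature.

So all translates subconverge smoothly, either to block solutions or to solutions with $f\equiv\pm\Lambda$. The latter are flat by Lemma 6.1. Therefore, deep inside a stretch, our surfaces are graphs over a single $\mu\times\R$ with uniformly small $C^{2,\alpha}$ norm. It follows that the solutions of a block form a compact set, which is finite by nondegeneracy. It also follows that every solution on a long chain is uniformly close to a surface patched from block solutions.

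Conversely, a patched surface satisfies (\ref{eq}) up to an error that tends to zero. Patching the inverses of the block operators with slowly varying cut-off functions gives an approximate inverse of its linearization, and hence a uniformly bounded inverse. The inverse function theorem provides exactly one solution in a $C^{2,\alpha}$-neighbourhood of fixed size, and this solution is nondegenerate.

The same patching applies to $L-\zeta$, for $\zeta$ on a thin contour through $0$ that encloses the positive eigenvalues and avoids the block spectra. The ranks of the corresponding spectral projections therefore add. Since non-real eigenvalues come in conjugate pairs, the signs multiply. \eop

We use the name of a block also for its matrix $\sum\sg M\,s^{n(M)}$, whose rows and columns are indexed by the lower and upper matchings.

\stat{Proposition 6.1.} {\it We have $I_k=s\frac{d}{ds}\log\det G$ and $I^\sigma_k=s\frac{d}{ds}\log\det G^\sigma$.}

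\pf The two cases have the same proof. Let $M$ be a solution of $\sB$ with $\mu$ on the cap and $\nu$ at infinity. Along $\Gamma$, the vertical part of $\eta$ is at most the horizontal part of the unit tangent, so $\int_\Gamma|\eta_3|\le\ell(\mu)$. Integration of $\Delta_Mx_3=fN_3^2$ gives
\[
\ell(\nu)\le\ell(\mu)+\int_MfN_3^2 .
\]
Since $f<0$, either $\ell(\nu)<\ell(\mu)$ or $M$ is the flat solution over $\mu$. If we order the matchings by length, $\sB$ is thus triangular with ones on the diagonal. So is its transpose $\sB^*$.

Lemmas 4.2 and 6.2, applied to two chains with caps, give
\[
G=\sB\,\sK_+\sB^*=\sB\,\sK_+\sK_-\sK_+\sB^* .
\]
The matrix $G$ is the identity modulo $s$, hence invertible. It follows that
\begin{equation}
\det\sK_+=\det G,\qquad\sK_-=\sK_+^{-1}. \label{inv}
\end{equation}

Now form a long solid torus from $\sK_+$ and $\sK_-$, and call its function $h$. Let $z_-<z_+$ be the middle levels of the stretches just below and just above $\sK_+$. Consider the admissible path
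\[
f_\lambda=(1-|\lambda|)h+\lambda\Lambda,\qquad-1\le\lambda\le1,
\]
reparametrized so as to be constant near $\lambda=0$. Each $f_\lambda$ is constant on both stretches, so the curvature bound in the proof of Lemma 6.2 holds uniformly. For $\lambda\ge0$ we have $f_\lambda=\Lambda$ on the stretch about $z_+$. By Lemma 6.1, all solutions are almost flat near $z_+$, and $z_+$ is a regular value for all of them. Likewise $z_-$ is regular for all solutions with $\lambda\le0$. Both facts persist under a small generic perturbation of the path away from $\lambda=0$.

Compute (\ref{wind}) with the level $z_+$ where $\lambda>0$ and the level $z_-$ where $\lambda<0$. Only the solutions at $\lambda=0$ contribute. By Lemma 6.2 and (\ref{inv}),
\[
I_k=\sum_{\lambda=0}\sg M\;n(M;z_-,z_+)\,s^{n(M)}
=\operatorname{tr}\Bigl(s\frac{d\sK_+}{ds}\,\sK_-\Bigr)=s\frac d{ds}\log\det G .
\]
As $m$ was arbitrary, the proposition follows. \eop

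\stat{Proposition 6.2.} {\it We have $J_k=s\frac d{ds}\log E_k$. The series $J_k^\sigma$ and $s\frac d{ds}\log E_k^\sigma$ agree in all degrees $n\equiv2\pmod 4$.}

\pf The components of a solution determine a partition of the points $p_j$. The contribution of each partition to $I_k$ is independent of the path, so we may choose a convenient path for each. Call a part {\it large} if it has at least four points.

If $f$ is constant, distinct components have disjoint horizontal projections. Otherwise we could translate one of them vertically until it first touched the other. So a partition contributes only if its parts have disjoint convex hulls.

Suppose there are two large parts. Take $q:D\to[0,1]$ equal to $0$ on one hull and to $1$ on the other, and put $f_\lambda=(\lambda+q)/8$ for $|\lambda|\le2$. By (\ref{zero}) this path has no solution with the given partition, and the contribution is zero.

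There remain the partitions with one large part, of $2j$ points, and $k-j$ pairs. The pairs bound flat annuli, which affect neither signs nor winding numbers. So each such partition contributes $J_j$. Each pair cuts off an arc of $\partial D$ that misses the large part; mark the initial point of that arc. By matching brackets, every set of $k-j$ points is marked for exactly one partition. Hence
\[
I_k=\sum_{j=2}^k\binom{2k}{k-j}J_j .
\]
Proposition 6.1, Theorem 2.2 and induction on $k$ give the first claim.

In the symmetric case, two components exchanged by $\sigma$ add a multiple of $4$ to $n$. So $n\equiv2\pmod4$ requires an invariant large part. Any further large part is excluded as above, with an invariant $q$. The set of marked points must now be invariant, which leaves $\binom{k}{(k-j)/2}$ choices, with $j\equiv k\pmod2$. Theorem 2.3 completes the induction. \eop

By Lemma 2.1, $J_{k,2d}\ne0$ for all $k\ge3$ and $d\ge k-1$, and $J^\sigma_{k,2d}\ne0$ if moreover $d$ is odd. In these cases {\it every admissible path has a connected solution of genus $g$}.

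\sect{7. The limit-surfaces}

Fix $u\in\U_k$ which is not exceptional. Rotate the coordinates so that $x_1$ is injective on the countable set of Lemma 3.3, and put $q=x_1$. In the symmetric case, fix instead $u\in\U_k^\sigma$ which is not $\sigma$-exceptional, assume that $d$ is odd, and put $q=x_1^2+x_2^2$.

Apply Section 6 with $p_j=u_j$, $T=1/R$ and the path $(\lambda+q)/R$, $|\lambda|\le2$. Then dilate by $R$. For a sequence $R=R_i\to\infty$ we get connected embedded $f_i$-surfaces $M_i\subset\R^2\times S^1$ of genus $g$. They are bounded by the circles $\{Ru_j\}\times S^1$, and
\[
f_i=R^{-2}\bigl(\lambda_i+q(\bar x/R)\bigr),\qquad\lambda_i\to\lambda .
\]
We pass to subsequences freely.

By (\ref{area}), $M_i$ has area at most $4kR$. Thus $\int|\vec H|\to0$, and $\int|A|^2\to8\pi d$ by (\ref{gb}). Let $C(y,r)$ be the solid vertical cylinder of radius $r$ about $y\in\R^2$. The field $(\bar x-y)/\max(r,|\bar x-y|)$ is the gradient of a convex function. Inserting it in (\ref{fv}) gives, for every compact piece $M'\subset M_i$,
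\begin{equation}
\operatorname{area}\bigl(M'\cap C(y,r)\bigr)\le r\bigl(\operatorname{length}\partial M'+o(1)\bigr). \label{lin}
\end{equation}

So Lemma 4.1 applies to any horizontal translates of the $M_i$. The limits are minimal, and their ends are Scherk-ends by Theorem 2.1. A component without boundary has an even number of ends, whose directions add up to zero. If it has only two, it is flat, since a horizontal coordinate is then bounded and harmonic on it.

The limit of $M_i-Ru_j$ lies in a wedge. So its only component is the one with boundary. This component has an odd number of ends, and their directions add up to a boundary flux of norm at most $1$. By Lemma 3.1(a) it has just one end. A horizontal coordinate is again bounded, and it vanishes on the boundary. The limit is therefore a flat half-annulus, and the convergence is smooth.

\medskip\noindent{\it Centres.} Call a sequence $y_a=y_a^i\in\R^2$ a {\it centre} if the maximum of $|A|$ on $M_i\cap C(y_a,1)$ stays bounded away from zero. Let $M^a$ be the limit of $M_i-y_a$. Either it is not flat, or its set $S$ is not empty. In both cases it has an even number $\ge4$ of ends, counted with multiplicity.

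For large $\rho$, the piece $M_i^a=M_i\cap C(y_a,\rho)$ has almost geodesic boundary and even Euler characteristic. Its total curvature is bounded away from zero, so by (\ref{gb}) it is close to a positive multiple of $8\pi$. We can therefore choose a maximal family of centres whose mutual distances tend to infinity, and it has at most $d$ members.

\medskip\noindent{\it Strips.} Away from these centres, all limits are unions of flat vertical annuli. So the rest of $M_i$ consists of long annuli, foliated by almost vertical loops, which we call {\it strips}. The flux across these loops approximates the direction of the strip. It changes by at most $\int|\vec H|=o(1)$ along the strip. Hence each strip is asymptotically straight. It joins two different centres, or a centre to a boundary circle; it cannot join two boundary circles because $M_i$ is connected. The strips at $y_a$ correspond to the ends of $M^a$ with multiplicity, and they have the same limiting directions. In particular, $\sum_a\chi(M_i^a)=-2d$.

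Take any nonempty set of centres. The strips that leave it are even in number, and their limiting directions add up to zero. There are at least four of them: cut each along a loop and apply (\ref{lin}) about one centre of the set. Consequently, if we rescale the centres and merge those with the same limit, each resulting point satisfies the vertex condition of Definition 3.1.

We must show that there is only one centre. The first step is to exclude exponentially small necks.

\stat{Lemma 7.1.} {\it For each centre, $\int_{M_i^a}N_3^2\ge e^{-o(R)}$.}

\pf We first claim that, over any compact subset of $M^a\setminus S$, distinct sheets of $M_i$ are at distance at least $e^{-o(R)}$. Suppose that two of them come within $e^{-cR}$, with $c>0$. The gap between them is a positive solution of a linear elliptic equation. By Harnack's inequality it is $O(e^{-cR})$ on compact subsets of that component of $M^a\setminus S$. Fix a linear function on $\R^2$ that vanishes on none of the strip directions. It increases along some end of this component. Follow the two sheets along that end.

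Far from the centres, the equation for the gap tends to Laplace's equation. Positive harmonic functions on $\R\times S^1$ are constant. So the logarithmic derivative of the gap tends to zero there, and along the whole strip the gap changes by a factor $e^{o(R)}$. The two sheets thus reach the next centre still exponentially close, and we repeat the argument. The linear function prevents any centre from being visited twice. After at most $d$ steps we arrive at a boundary circle with two sheets, whereas the limit there has multiplicity one. This proves the claim.

If $M^a$ is not flat, the lemma is clear. Otherwise take a point of $S$, a thin vertical cylinder about it, and a level $z$ that misses $S$. Near this level and inside the doubled cylinder, $M_i$ consists of almost vertical sheets. By the claim, their mutual distances exceed $4\omega$, where $\omega\to0$ and $\omega\ge e^{-o(R)}$. By Lemma 4.1, two of them are connected inside the thin cylinder. So there is a point of $M_i$ whose horizontal projection $y$ is at distance at least $2\omega$ from all the level curves at height $z$. Then $M_i\cap C(y,\omega)$ misses the band $|x_3-z|<\omega$.

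Let $\varphi(\bar x)\ge0$ be supported in $C(y,\omega)$, equal to $1$ on $C(y,\omega/2)$, with $|D\varphi|\le3/\omega$. Let $\beta(x_3)$ be periodic, with $|\beta|\le1$ and $\beta'=1$ outside the band. Formula (\ref{fv}) with $Z=\varphi\beta e_3$ gives
\[
\int_{M_i}\varphi=\int_{M_i}\bigl(N_3\langle D(\varphi\beta),N\rangle-\varphi\beta f_iN_3^2\bigr)\le\frac{\rm const}{\omega}\int_{M_i^a}|N_3| .
\]
By monotonicity, the left side is at least a constant times $\omega^2$. Since $M_i^a$ has bounded area, $\int_{M_i^a}N_3^2\ge{\rm const}\cdot\omega^6$. \eop

\stat{Lemma 7.2.} {\it For each centre, $Y_a=\lim y_a/R$ satisfies $\lambda+q(Y_a)=0$.}

\pf Take $\delta>0$ small. The region between $C(RY_a,\delta R)$ and $C(RY_a,2\delta R)$ is then at distance comparable to $R$ from all centres and boundary circles. We show that $|N_3|\le e^{-cR}$ there, for some $c>0$.

Write a strip as a graph $w(\xi,x_3)$ over a vertical plane, with $\xi$ horizontal. Since $f_i$ does not depend on $x_3$, the function $v=\partial_3w$ solves a homogeneous linear equation that tends to Laplace's equation. It has mean zero on each circle $\xi={\rm const}$. A harmonic function with this property and with $|v|\le1$ on $[-1,1]\times S^1$ satisfies
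\[
|v(0,\cdot)|\le\sum_{l\ne0}\frac1{\cosh2\pi l}<\frac12 .
\]
By compactness, for large $i$ the maximum of $|v|$ on a circle is at most half its maximum within unit distance of that circle. Iteration gives the exponential bound.

Now let $\psi(\bar x)\ge0$ equal $1$ on the inner cylinder and vanish outside the outer one, with $|D\psi|\le1$. The conormal of $M_i$ is horizontal, so (\ref{fv}) with $Z=\psi e_3$ gives
\[
\int_{M_i}\psi f_iN_3^2=\int_{M_i}N_3\langle D\psi,N\rangle=O(Re^{-cR}).
\]
Suppose $\lambda+q(Y_a)\ne0$. For small $\delta$, the function $f_i$ has a fixed sign on the support of $\psi$, and $|f_i|\ge{\rm const}\cdot R^{-2}$ there. By Lemma 7.1, the left side then has modulus at least $e^{-o(R)}$, a contradiction. \eop

Next we show that all $Y_a$ are zero. They lie in the polygon spanned by the $u_j$. None of them is a corner $u_j$. Indeed, the strips leaving the centres with that limit would point into an open half-plane, except possibly the one that ends on the $j$-th boundary circle. This contradicts Lemma 3.1(b). So the $Y_a$ are the vertices of a network as in Lemma 3.3.

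In the general case they all have the same first coordinate, by Lemma 7.2. Our choice of axes then allows only one extreme vertex, so all $Y_a$ coincide. Their common value is the critical point of the strictly convex function $\sum_j|Y-u_j|$, namely $0$.

In the symmetric case, $\sigma$ permutes the centres up to bounded distances. The numbers $\chi(M_i^a)$ are even and add up to $-2d\equiv2\pmod4$. So one centre is fixed by $\sigma$, and we may take it to be $y_1=0$. Lemma 7.2 gives $\lambda=0$, and then $Y_a=0$ for all $a$.

In both cases, the strip that ends on the $j$-th boundary circle has limiting direction $u_j$. Suppose there are two or more centres. Translate $y_1$ to the origin and rescale the set of centres to diameter one. In the limit we get a network with leg directions $u$ and with at least $2$ and at most $d$ vertices. In the symmetric case, legs $j$ and $j+k$ issue from opposite points. This contradicts the choice of $u$.

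Hence there is exactly one centre, and it has exactly $2k$ strips. Their directions are distinct, so every end of $M^1$ has multiplicity one, and so has every component. By Lemma 4.1, $M_i-y_1$ converges smoothly to the embedded minimal surface $M^1$. Outside a fixed cylinder, both surfaces consist of $2k$ annuli. Therefore $M^1$ is connected and has genus $g$. It is a saddle tower with end directions $u$, and it is $\sigma$-invariant in the symmetric case. With Lemma 3.2, this proves items (i) and (ii) of Theorem 1.1.

Now let $k=3$. If $g$ is odd, then $d$ is odd. By Lemma 3.2, every $u\in\U_3$ is covered by one of the two cases above. If $g$ is even, take Karcher's tower with directions $u$ (see \cite{Ka}, \cite{PT}) and period $2e_3/d$. Its quotient by $e_3$ has genus $g$. This proves (iii).

Finally, a translation that preserves one of our surfaces in $\R^3$ preserves two non-parallel asymptotic planes, so it is vertical. Let $e_3/m$ generate the translation group. The corresponding quotient has $2k$ Scherk-ends, and it is orientable as in Section 5. If its genus is $g'$, then $d=m(g'+k-1)$. So $m>1$ gives a proper divisor of $d$ which is at least $k-1$. This completes the proof of Theorem 1.1.

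\medskip\noindent REMARK: The Weierstra\ss\ data of saddle towers with given $(g,k)$ and distinct end directions form an open subset of a real-analytic set, and hence a countable union of analytic manifolds. By Theorem 1.1(i) and Sard's theorem, over every open subset of $\U_k$ the map to the end directions is somewhere a submersion on one of these manifolds. So, near each point of an open dense subset of $\U_k$, the towers can be chosen to depend analytically on $u$. Up to rotation, this gives continuous families with $2k-3$ parameters.

\begin{thebibliography}{MRB}

\bibitem[Al]{Al} W. K. Allard, {\it On the first variation of a varifold}, Ann. of Math. 95 (1972); {\it On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975).

\bibitem[Ch]{Ch} H. Chen, {\it Gluing Karcher--Scherk saddle towers II: Singly periodic minimal surfaces}, arXiv:2107.06957.

\bibitem[CCL]{CCL} H. Chen, P. Connor and K. Li, {\it Catenoid limits of singly periodic minimal surfaces with Scherk-type ends}, arXiv:2206.08550.

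\bibitem[CP]{CP} Q. Chen and J. H. Przytycki, {\it The Gram determinant of the type B Temperley--Lieb algebra}, arXiv:0802.1083.

\bibitem[CS]{CS} H. I. Choi and R. Schoen, {\it The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. 81 (1985).

\bibitem[DGG]{DGG} P. Di Francesco, O. Golinelli and E. Guitter, {\it Meanders and the Temperley--Lieb algebra}, Comm. Math. Phys. 186 (1997), arXiv:hep-th/9602025.

\bibitem[F]{F} F. B. Fuller, {\it An index of fixed point type for periodic orbits}, Amer. J. Math. 89 (1967).

\bibitem[GL]{GL} J. J. Graham and G. I. Lehrer, {\it The representation theory of affine Temperley--Lieb algebras}, Enseign. Math. 44 (1998).

\bibitem[HMR]{HMR} L. Hauswirth, F. Morabito and M. M. Rodr\'{\i}guez, {\it An end-to-end construction for singly periodic minimal surfaces}, arXiv:0807.0973.

\bibitem[HW]{HW} D. Hoffman and B. White, {\it On the number of minimal surfaces with a given boundary}, arXiv:0807.0933.

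\bibitem[Ka]{Ka} H. Karcher, {\it Embedded minimal surfaces derived from Scherk's examples}, Manuscripta Math. 62 (1988).

\bibitem[MRB]{MRB} F. Mart\'{\i}n and V. Ramos Batista, {\it The embedded singly periodic Scherk--Costa surfaces}, Math. Ann. 336 (2006).

\bibitem[MR]{MR} W. H. Meeks III and H. Rosenberg, {\it The geometry of periodic minimal surfaces}, Comment. Math. Helv. 68 (1993).

\bibitem[MW]{MW} W. H. Meeks III and M. Wolf, {\it Minimal surfaces with the area growth of two planes: the case of infinite symmetry}, J. Amer. Math. Soc. 20 (2007).

\bibitem[MS]{MS} A. Morin-Duchesne and Y. Saint-Aubin, {\it A homomorphism between link and XXZ modules over the periodic Temperley--Lieb algebra}, arXiv:1203.4996.

\bibitem[PT]{PT} J. P\'erez and M. Traizet, {\it The classification of singly periodic minimal surfaces with genus zero and Scherk-type ends}, Trans. Amer. Math. Soc. 359 (2007).

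\bibitem[RS]{RS} H. Rosenberg and G. Smith, {\it Degree theory of immersed hypersurfaces}, arXiv:1010.1879.

\bibitem[SRB]{SRB} M. F. da Silva and V. Ramos Batista, {\it Scherk saddle towers of genus two in $\R^3$}, arXiv:0906.1546.

\bibitem[TT]{TT} F. Tomi and A. J. Tromba, {\it Extreme curves bound embedded minimal surfaces of the type of the disc}, Math. Z. 158 (1978).

\bibitem[T]{T} M. Traizet, {\it Construction de surfaces minimales en recollant des surfaces de Scherk}, Ann. Inst. Fourier 46 (1996).

\bibitem[W1]{W1} B. White, {\it The space of $m$-dimensional surfaces that are stationary for a parametric elliptic functional}, Indiana Univ. Math. J. 36 (1987).

\bibitem[W2]{W2} B. White, {\it Curvature estimates and compactness theorems in 3-manifolds for surfaces that are stationary for parametric elliptic functionals}, Invent. Math. 88 (1987).

\bibitem[W3]{W3} B. White, {\it New applications of mapping degrees to minimal surface theory}, J. Differential Geom. 29 (1989).

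\bibitem[YLR]{YLR} A. J. Yucra Hancco, G. A. Lobos and V. Ramos Batista, {\it Explicit minimal Scherk saddle towers of arbitrary even genera in $\R^3$}, arXiv:1308.5962.

\end{thebibliography}
\end{document}
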